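\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\EE{\mathbb{E}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\Ber{\mathrm{Ber}}
\newcommand\ex{\mathrm{ex}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The strong spectral law for sparse and heavy-tailed iid matrices}
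\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_n$ be an $n\times n$ matrix with iid complex entries, whose law may depend on $n$. Suppose that the entries tend to zero in probability and that the distance between two rows converges in distribution, with some positive moment bounded. We prove that the spectral distribution of $A_n$ converges almost surely, and that the limit is the circular law precisely when this distance tends to $\sqrt2$.

In particular, the sparse circular law holds almost surely in the whole range $pn\to\infty$. We also obtain almost sure convergence when $pn$ is constant, which answers a question of Sah, Sahasrabudhe and Sawhney, and for heavy-tailed entries without a density.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues $\lambda_1,\dots,\lambda_n$ of an $n\times n$ matrix $M$ are recorded by its \emph{spectral distribution}
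\[\mu_M=n^{-1}\sum_{i}\delta_{\lambda_i}.\]
For matrices with iid entries the basic limiting object is the \emph{circular law}, the uniform probability measure on the unit disc. Following work of Girko \cite{Gir}, Bai \cite{Bai} and many others, the case of a fixed entry law was settled by Tao and Vu \cite{TV10}.

\begin{theorem}[Tao and Vu]\label{thm:TV}
Let $\xi$ have mean $0$ and variance $1$, and let the entries of $A_n$ be iid copies of $n^{-1/2}\xi$. Then $\mu_{A_n}$ converges to the circular law almost surely.
\end{theorem}

In a sparse matrix, each entry is retained with probability $p=p_n\to0$ and is otherwise set to zero. The circular law was extended to smaller and smaller $p$ in \cite{GT,TV08,Wood,BR}, until Rudelson and Tikhomirov \cite{RT} reached the optimal condition $pn\to\infty$ for real $\xi$. Sah, Sahasrabudhe and Sawhney \cite{SSSa} then found a much shorter proof, which also covers complex $\xi$.

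\begin{theorem}[Rudelson and Tikhomirov; Sah, Sahasrabudhe and Sawhney]\label{thm:SSS}
Let $\EE|\xi|^2=1$, let $p\to0$ and $pn\to\infty$, and let the entries of $A_n$ be iid copies of $(pn)^{-1/2}\Ber(p)\cdot\xi$. Then $\mu_{A_n}$ converges to the circular law in probability.
\end{theorem}

The mode of convergence here is weaker than in Theorem~\ref{thm:TV}. Almost sure convergence was proved by Tao and Vu \cite{TV08} for $pn=n^{\eps}$, given $2+\eps$ moments, and by Basak and Rudelson \cite{BR} for $pn>\exp(c\sqrt{\log n})$, given subgaussian tails. When $pn$ is constant, Sah, Sahasrabudhe and Sawhney \cite{SSSb} proved that Bernoulli matrices have a limiting law in probability, and left almost sure convergence as an open problem.

We close these gaps. Let us say that random measures $\mu_n$ converge \emph{strongly} to $\mu$ if
\[\PP\Big(\Big|\int\varphi\,d\mu_n-\int\varphi\,d\mu\Big|>\eps\Big)=n^{-\omega(1)}\]
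for each bounded continuous $\varphi$ and each $\eps>0$. By the Borel--Cantelli lemma this implies almost sure convergence, however the matrices of different sizes are coupled.

\begin{theorem}\label{thm:sparse}
Under the hypotheses of Theorem~\ref{thm:SSS}, $\mu_{A_n}$ converges strongly to the circular law.
\end{theorem}

Our proof does not need the entries to have the form $\Ber(p)\cdot\xi$, or to have a variance, or to lead to the circular law. The following is our main theorem.

\begin{theorem}\label{thm:main}
Let $\xi_n$ be complex random variables that tend to $0$ in probability, and let the entries of $A_n$ be iid copies of $\xi_n$. Let $D_n$ be the Euclidean distance between the first two rows of $A_n$. Suppose that $D_n$ converges in distribution to $D$, and that $\sup_n\EE D_n^{2\alpha}<\infty$ for some $\alpha\in(0,1]$.

Then $\mu_{A_n}$ converges strongly to a rotation invariant probability measure $\mu_D$, which depends only on the law of $D$. Moreover, $\mu_D$ is the circular law if and only if $D=\sqrt2$ almost surely.
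\end{theorem}

A formula for $\mu_D$ is given at \eqref{eq:formula}. We record three special cases, the first of which contains Theorems~\ref{thm:TV} and~\ref{thm:sparse}.

\begin{corollary}\label{cor}
Let the entries of $A_n$ be iid copies of $\xi_n$.
\begin{enumerate}[(a)]
\item Suppose $\EE\xi_n\to0$ and $n\operatorname{Var}\xi_n\to1$. If Lindeberg's condition
\[n\,\EE|\xi_n|^2\one_{|\xi_n|>\eps}\to0\qquad\text{for all }\eps>0\]
holds, then $\mu_{A_n}$ converges strongly to the circular law. If it fails, then $\mu_{A_n}$ does not converge to the circular law, even in probability.
\item If $\xi_n=\Ber(d/n)\cdot\xi$, where $d>0$ is fixed and $\xi$ has a finite moment of some positive order, then $\mu_{A_n}$ converges strongly.
\item If $\xi_n=\xi/t_n$, where $\PP(|\xi|>t)$ is regularly varying with index $-s\in(-2,0)$ and $n\PP(|\xi|>t_n)\to1$, then $\mu_{A_n}$ converges strongly to a law depending only on $s$.
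\end{enumerate}
\end{corollary}

The limit in (c) was found by Bordenave, Caputo and Chafa\"{\i} \cite{BCC}, whose hypotheses include a bounded density for $\xi$. Hermitian ensembles of comparable generality were studied in \cite{BGM,Jung}, where small singular values play no role. We do not know whether the moment condition in Theorem~\ref{thm:main} can be dropped.

There has been much recent progress on neighbouring models. Han and Song \cite{HS} prove circular laws, including almost sure ones, for sparse deterministic variance profiles. Their hypothesis on the entry law excludes atoms, and so excludes $\Ber(p)\cdot\xi$. He and Huang \cite{HH} prove the oriented Kesten--McKay law for regular digraphs, in probability. A preprint of Bai and Hu \cite{BH} states an almost sure circular law under Lindeberg's condition for the corners of a single infinite array, a setting in which the law of an entry cannot change with $n$.\footnote{We make no use of \cite{BH}. Step III of its proof replaces the small singular values of $A_n-zI$ by the distances from $z$ to the eigenvalues, which we have not been able to justify for non-normal matrices.}

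The main ingredient in Theorem~\ref{thm:main} is an estimate for the least singular value that fails with superpolynomially small probability. Write $Q(\xi,t)=\sup_{y\in\C}\PP(|\xi-y|\le t)$, and write $\sigma_1\ge\dots\ge\sigma_n$ for singular values.

\begin{theorem}\label{thm:lsv}
Let the entries of $A_n$ be iid copies of $\xi_n$, where $|\xi_n|\le e^{(\log n)^2}$ and
\[\liminf_{n}\,n\big(1-Q(\xi_n,1/n)\big)>1.\]
Then for every $R>0$,
\[\int_{|z|\le R}\PP\Big(\sigma_n(A_n-zI)\le\exp\big(-e^{(\log\log n)^4}\big)\Big)\,d^2z=n^{-\omega(1)}.\]
\end{theorem}

For comparison, when $\xi_n=\Ber(d/n)$ with $d>1$, the corresponding theorem in \cite{SSSb} has threshold $e^{-\eps n}$ and probability $o(1)$. It is remarked there that the proof gives $\exp(-n^{1/2+o(1)})$ and $(\log n)^{-\Omega(1)}$.

\section{Description of the approach}\label{sec:sketch}

Write $A=A_n$ and, for $\eta\ge0$, put
\[f_\eta(z)=\frac1{2n}\sum_{i=1}^n\log\big(\sigma_i(A-zI)^2+\eta^2\big).\]
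Girko's identity says that $\mu_A=(2\pi)^{-1}\Delta f_0$. As long as $\eta\ge\exp(-n^{1/4})$, a single row has little influence on $f_\eta$, which is therefore sharply concentrated. Theorem~\ref{thm:lsv} lets us replace $f_0$ by such an $f_\eta$. After that we only need to compute expectations.

The difficulty in Theorem~\ref{thm:lsv} is that a sparse row contains very little randomness. If a row has about $d$ non-zero entries, then Littlewood--Offord estimates bound the chance that it lies near the span of the other rows only by a power of $1/d$. We amplify this weak bound with the swapping method of Kahn, Koml\'os and Szemer\'edi \cite{KKS}; see also \cite{TV06}. We exchange a \emph{heavy} row, which has many entries, for an artificial \emph{light} row with a bounded number of entries. We show that this multiplies the probability of near-singularity by a large constant. Since the exchange can be repeated $\Omega(\log n)$ times, the original probability must have been tiny.

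To make an exchange we need to know that near-kernel vectors are spread out, and that a constant proportion of the heavy rows take part in any near-dependency. For this we borrow two ideas from \cite{SSSa,SSSb}: unique neighbourhood expansion, and the use of rows of atypically high degree. We combine them with a sampling theorem for half-spaces.

To describe the expectations, put
\begin{equation}\label{eq:Psi}
\Psi(\lambda)=-\tfrac12\log\EE e^{-\lambda D^2}=\sigma^2\lambda+\int_{(0,\infty)}(1-e^{-\lambda w})\,\Pi(dw),\qquad d_\infty=\Psi(\infty).
\end{equation}
The second expression is the L\'evy--Khintchine representation, which exists by Lemma~\ref{lem:centre}. For $r,\eta>0$, consider the distributional equation
\begin{equation}\label{eq:rde}
h\overset{d}{=}\frac{a}{r+ab},\qquad\text{where $a,b$ are iid and}\quad\EE e^{-\lambda a}=\exp\big(-\lambda\eta-\EE\Psi(\lambda h)\big).
\end{equation}
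For stable laws this is the equation of \cite{BCC}. We will see that it has a unique solution $h\in[0,1/\eta]$ and that, at continuity points $r>0$,
\begin{equation}\label{eq:formula}
\mu_D\big(\{z:|z|^2\le r\}\big)=\lim_{\eta\to0}F_\eta(r),\qquad F_\eta(r)=\EE\frac{r}{r+ab}.
\end{equation}
The resolvent of our matrix satisfies \eqref{eq:rde} up to a polynomially small error. From this alone we deduce that, when $d_\infty>1$, the expected proportion of singular values below $\eta$ is $O(\eta^c)$ for $\eta\ge n^{-c}$.

Section~\ref{sec:prelim} sets up the heavy and light rows. Sections~\ref{sec:spread} and~\ref{sec:left} describe the near-kernel vectors. Section~\ref{sec:compare} compares the two kinds of row, and Section~\ref{sec:swap} proves Theorem~\ref{thm:lsv}. In Section~\ref{sec:complete} we deduce the convergence in Theorem~\ref{thm:main} from two lemmas on expectations, which are proved in Sections~\ref{sec:conv} and~\ref{sec:edge}. Section~\ref{sec:circ} determines when the limit is circular. Routine computations and the deduction of Corollary~\ref{cor} are in Appendix~\ref{sec:app}.

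\section{Some preliminaries}\label{sec:prelim}

Throughout, $n$ is large, $\ell=\lceil\log n\rceil$ and $\xi=\xi_n$. An event holds \emph{with overwhelming probability} (wop) if it has probability $1-n^{-\omega(1)}$. For $x\in\C^n$ we write $x_s^*$ for the $\lceil s\rceil$th largest of the $|x_i|$, and $x_S$ for the restriction of $x$ to $S$. Unmarked norms are Euclidean or operator norms. All our arguments remain valid when $n$ runs through a subsequence.

Until the end of Section~\ref{sec:swap} we work under the hypotheses of Theorem~\ref{thm:lsv}. Fix $\beta\in(0,1)$ with $n(1-Q(\xi,1/n))\ge1+\beta$. We take $z$ uniform on $\{|z|\le R\}$, independently of everything else, and put $M=A-zI$. We fix $K\ge1$ and aim for a failure probability $O(n^{-K})$. Four constants are chosen in turn: $\delta$ is small in terms of $\beta$; $\gamma$ is small in terms of $\delta$; the integer $m$ is large in terms of $\delta$ and $K$; and $d_1$ is large in terms of all of these.

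We begin by isolating a Bernoulli variable inside $\xi$.

\begin{lemma}\label{lem:decomp}
There are $L$ and $d$, with $2e^{\ell^2}\le L\le\exp(e^{O((\log\ell)^3)})$ and $1+\beta\le d\le\ell^3$, and a representation $\xi\overset d=\xi^0+\eps\zeta$ in which $\eps\sim\Ber(d/n)$ is independent of $(\xi^0,\zeta)$ and
\[|\xi^0|,\,|\xi^0+\zeta|\le L/2,\qquad\PP(|\zeta|\ge1/L)\ge1/2.\]
Moreover, with $\Lambda=L^{\ell^{16}}$ and $\tau_0=\Lambda^{-40\ell}$, we are in one of the following cases.
\begin{itemize}
\item The \emph{dense case}: $d=\ell^3$.
\item The \emph{sparse case}: there is $y_0\in\C$ with $|y_0|\le L$ such that $|\xi-y_0|\ge1/L$ whenever $\eps=1$, and $n\PP(|\xi-y_0|>\tau_0)=(1+o(1))d$.
\end{itemize}
\end{lemma}

We accordingly write $A_{ij}=\xi^0_{ij}+\eps_{ij}\zeta_{ij}$. Any fixed power of $n$ is $L^{o(1)}$, and all the matrices we meet have norm at most $L^2$. Put $s_0=1$ in the dense case and $s_0=\ell^8$ in the sparse case. A vector is \emph{short} if it has at most $s_0$ non-zero coordinates.

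In the sparse case, put $B_{ij}=A_{ij}-y_0$. Call $(i,j)$ \emph{visible} if $|B_{ij}|>\tau_0$ and \emph{strong} if $\eps_{ij}=1$, and regard it as a directed edge from $i$ to $j$.

\subsection{Heavy rows and light rows}
The \emph{pattern} $(\eps_{ij})_j$ of row $i$ has law $\PP_d=\Ber(d/n)^{\otimes n}$. Let $d_+=\max(d,d_1)$, and let $\QQ$ be $\PP_{d_+}$ conditioned on having at most $2d_+$ ones. Then $\QQ\le2\PP_{d_+}$ and $\pi_0\QQ\le\PP_d$, where $\pi_0=d_1^{-2d_1}/2$.

We may therefore generate the patterns as follows. Put each index in a set $T$ with probability $\beta/8$, and each element of $T$ in a set $H$ with probability $\pi_0$, all independently. Then draw independent patterns from $\PP_d$ outside $T$, from $\QQ$ on $H$, and from $(\PP_d-\pi_0\QQ)/(1-\pi_0)$ on $T\setminus H$. The rows in $H$ are the \emph{heavy} rows.

In the dense case we call every index \emph{live}. In the sparse case, $j$ is live if it starts a directed path of strong edges on $s_0+1$ vertices, all outside $T$. Either way, liveness does not depend on the rows in $T$. For $a\in H$ put
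\begin{equation}\label{eq:Va}
V_a=\{j: j\text{ is live and }|\zeta_{aj}|\ge1/L\},
\end{equation}
unless this set has fewer than $\delta n$ elements, in which case put $V_a=[n]$. Call $a$ \emph{rich} if $\sum_{j\in V_a}\eps_{aj}\ge\delta d_+/2$.

For each $a\in H$, draw independent uniform \emph{positions} $j_1,\dots,j_{2m}\in V_a$ and define the \emph{light} row
\[Y_a=\sum_{k=1}^{2m}(-1)^k\zeta_{aj_k}e_{j_k}.\]
Finally, let $a_1,a_2,\dots$ be a uniformly random ordering of $H$. Let $M_i$ be obtained from $M$ by replacing row $a$ with $Y_a$ for each $a\in\{a_1,\dots,a_i\}$. We only use $i\le\ell/(2m)$, and events involving $M_i$ are understood to include the condition $|H|>\ell$.

\begin{lemma}\label{lem:basic}
The following hold wop.
\begin{enumerate}[(a)]
\item $|H|\ge\beta\pi_0n/16$, and \eqref{eq:Va} holds for every $a\in H$.
\item At most $\gamma|H|/2$ elements of $H$ are not rich.
\item $|z|\ge1/L$, and $\|Mw\|,\|M^Tw\|\ge\|w\|/\Lambda$ for all short $w$.
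\end{enumerate}
\end{lemma}

Lemmas~\ref{lem:decomp} and~\ref{lem:basic} are proved in Appendix~\ref{sec:app}. We also need the sampling theorem of Haussler and Welzl \cite{HW}, in the form given in \cite{BEHW}. We apply it to half-spaces in $\R^{k-1}$, which have VC dimension $k$.

\begin{fact}\label{fact:vc}
Take $N\ge\max(k,8/\theta)$ independent samples from a probability measure on $\R^{k-1}$. The probability that some half-space of measure at least $\theta$ contains no sample is at most $2(2eN/k)^k2^{-\theta N/2}$.
\end{fact}

The same bound holds for sampling without replacement from a finite list of points, since such a sample can be coupled to contain a sample drawn with replacement.

\section{Expansion and spreadness of near-kernel vectors}\label{sec:spread}

In this section we show that a near-kernel vector which is not essentially short has linearly many coordinates that are not too small.

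\begin{lemma}\label{lem:spread}
Wop the following holds, both for $M$ and for $M^T$. If $|J|\le\ell$ and $\|x\|_\infty\le1$, then
\[x^*_{s_0}\le\Lambda\big(x^*_{\delta n}+\|(Mx)_{J^c}\|_\infty+\tau_0\big).\]
\end{lemma}

For small supports in the sparse case we adapt the unique neighbourhoods of \cite{SSSa}. Given a set $S$ of columns, let $U(S)$ consist of
\begin{itemize}
\item the rows $i\in S$ with no visible entry in $S$, and
\item the rows $i\notin S$ with exactly one visible entry in $S$, that entry being strong.
\end{itemize}
The next lemma is a union bound, which we defer to Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:expand}
In the sparse case there is $c_0=c_0(\beta)\in(0,1/8)$ such that the following hold wop.
\begin{enumerate}[(a)]
\item Each row and each column has at most $\ell^4$ visible entries.
\item If $|S|\le2c_0n/d$, then at least $n/2$ rows have no visible entry in $S$.
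\item If $\ell^2\le|S|\le c_0n/d$, then $|U(S)|\ge|S|/\ell^2$.
\end{enumerate}
\end{lemma}

Larger supports, and all supports in the dense case, are handled by Fact~\ref{fact:vc}.

\begin{lemma}\label{lem:tall}
There is an absolute constant $c_1>0$ such that the following holds wop. Suppose that $s\le c_1n$, $ds\ge\ell^3$ and $\log(en/s)\le c_1d$. If $|S'|=2s$, $|J|\le\ell$ and $x$ is supported on $S'$, then $|(Ax)_i|\ge x^*_s/(4L)$ for some $i\notin S'\cup J$.
\end{lemma}

\begin{proof}
Fix $s,S',J$, put $p=d/n$, and let $X$ be a row of $A$ restricted to $S'$. Consider a fixed $x$ with $x_s^*=1$. Choose a set $S_1$ of $\min(s,\lfloor1/p\rfloor)$ coordinates on which $|x_j|\ge1$. Condition on everything except $(\eps_j)_{j\in S_1}$, and let $y$ be the value of $X\cdot x$ when these variables all vanish.

If $|y|\ge1/(2L)$, then $|X\cdot x|\ge1/(2L)$ with probability at least $(1-p)^{|S_1|}\ge1/4$. Otherwise, the same inequality holds whenever exactly one of these $\eps_j$ equals $1$ and the corresponding $|\zeta_j|$ is at least $1/L$. In both cases the conditional probability is at least $(p/4)|\{j\in S_1:|\zeta_j|\ge1/L\}|$. Hence
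\[\PP\big(|X\cdot x|\ge1/(2L)\big)\ge\min(1,ps)/16.\]
So for some fourth root of unity $\omega$, the half-space $\{X:\Re(\omega X\cdot x)\ge1/(4L)\}$ in $\R^{4s}$ has measure at least $\min(1,ps)/64$.

The rows outside $S'\cup J$ provide at least $n/2$ independent samples. By Fact~\ref{fact:vc} and a union bound over $S'$ and $J$, the lemma fails at size $s$ with probability at most
\[\exp\big(O(s\log(en/s)+\ell^2)-\Omega(\min(n,ds))\big).\]
For small $c_1$ this is $e^{-\Omega(\ell^3)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
By symmetry it is enough to treat $M$. We claim that for each integer $s\in[s_0,\delta n]$ there is $s'\in[(1+\ell^{-7})s,2s]$ with
\begin{equation}\label{eq:onestep}
x_s^*\le L^4\big(x^*_{s'}+\|(Mx)_{J^c}\|_\infty+\tau_0\big).
\end{equation}
The lemma then follows from at most $2\ell^8$ applications of \eqref{eq:onestep}. Let $S\subset S'$ index the $s$ and the $s'$ largest coordinates of $x$.

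Suppose first that we are in the sparse case and $s\le c_0n/d$. Take $s'=s+\lceil s/\ell^7\rceil$. At most $2(\ell^4+1)s/\ell^7+\ell<s/\ell^2$ rows lie in $J\cup(S'\setminus S)$ or have a visible entry in $S'\setminus S$. Choose $i\in U(S)$ which is not one of these. Choose also $i'\notin S'\cup J$ with no visible entry in $S'$.

The contribution of $y_0$ cancels in $(Mx)_i-(Mx)_{i'}$. One of the remaining terms has modulus at least $x^*_s/L$: it is $-zx_i$ if $i\in S$, and it comes from the strong entry otherwise. The other terms add up to at most $2n\tau_0+2L^2x^*_{s'}$. This gives \eqref{eq:onestep}.

In every other situation Lemma~\ref{lem:tall} applies to $s$. This is clear in the dense case. In the sparse case, $c_0n/d<s\le\delta n$ forces $d>c_0/\delta$, and then $\log(en/s)\le\log(ed/c_0)\le c_1d$ because $\delta$ is small. We take $s'=2s$ and apply the lemma to $x_{S'}$. This gives $i\notin J$ with $x^*_s/(4L)\le|(Mx)_i|+\sqrt nL^2x^*_{s'}$.
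\end{proof}

\section{Near-dependencies use many heavy rows}\label{sec:left}

Our next task is to prove the following lemma, which supplies the rows that we will exchange.

\begin{lemma}\label{lem:left}
Let $0\le i\le\ell/(2m)$. With probability at least $1-n^{-K}$, every $u$ with
\begin{equation}\label{eq:u}
\|u\|_\infty=1\quad\text{and}\quad\|M_i^Tu\|_\infty\le\Lambda^{-20}
\end{equation}
satisfies $|u_a|\ge\Lambda^{-9}$ for at least $\gamma|H|$ indices $a\in H\setminus\{a_1,\dots,a_i\}$.
\end{lemma}

\subsection{Light rows do not create short dependencies}
In the sparse case, let $U^T(S)$ be the analogue of $U(S)$ for the transposed matrix, and let $\deg_S(k)$ be the number of visible edges from $S$ to $k$. Given a set $J$, define
\[\ex(S)=\sum_{k\in J}\deg_S(k)+\sum_{k\notin J}(\deg_S(k)-1)_+.\]

\begin{lemma}\label{lem:excess}
In the sparse case, fix $J$ with $|J|\le\ell$. With probability at least $1-n^{1-m/6}$, every $S$ with $|S|\le s_0$ and $U^T(S)\subset J$ has $\ex(S)<m/3$.
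\end{lemma}

\begin{proof}
Fix a non-empty $S$, and let $s=|S|$ and $t=|S\setminus J|$. The expectation of $n^{\ex(S)/2}\one_{U^T(S)\subset J}$ factorises over the columns. Each $\deg_S(k)$ is binomial with mean $(1+o(1))sd/n\le\ell^{12}/n$. So a column in $J$ contributes a factor $1+o(1/\ell)$. A column in $S\setminus J$ must have $\deg_S(k)\ge1$, and contributes at most $(1+o(1))sd/n$. Every other column contributes at most $1-(1-o(1))sd/n$.

Summing over the sets with given $S\cap J$ and $t$, we obtain at most
\[2\,\frac{n^t}{t!}\Big((1+o(1))\frac{sd}n\Big)^te^{-(1-o(1))sd}\le2\Big((1+o(1))\,de^{1-(1-o(1))d}\Big)^s\le2.\]
Here we used $s^t/t!\le e^s$ and $d\ge1+\beta$. The sum over all $S$ is at most $2^{\ell+1}(s_0+1)\le n$, and Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:notshort}
Let $0\le i\le\ell/(2m)$ and $I=\{a_1,\dots,a_i\}$. With probability at least $1-n^{-K}/2$, for every $u$ satisfying \eqref{eq:u} the vector $x=u_{I^c}$ has $x^*_{s_0}\ge\Lambda^{-5}$.
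\end{lemma}

\begin{proof}
List the $2mi\le\ell$ positions of the rows $Y_a$ with $a\in I$, and let $J$ be the set of values in the list. Call a position \emph{private} if it occurs only once. Conditionally on all the other randomness, the law of the list is at most $\delta^{-\ell}$ times the uniform law on $[n]^{2mi}$.

If some $Y_a$ has fewer than $m$ private positions, then at least $m/2$ terms of the list repeat an earlier term. So, outside an event of probability
\[\delta^{-\ell}\big(2^\ell(\ell/n)^{m/2}+n^{1-m/6}\big)\le n^{-K}/4,\]
each $Y_a$ with $a\in I$ has at least $m$ private positions and, in the sparse case, the conclusion of Lemma~\ref{lem:excess} holds for $J$. We also assume the conclusions of Lemmas~\ref{lem:basic} and~\ref{lem:expand}.

Suppose that $x^*_{s_0}<\Lambda^{-5}$, and note that
\begin{equation}\label{eq:split}
M_i^Tu=M^Tx+\sum_{a\in I}u_aY_a.
\end{equation}
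Some $a\in I$ has $|u_a|\ge\Lambda^{-2}$. Otherwise $\|x\|_\infty=1$, and the restriction $w$ of $x$ to its $s_0$ largest coordinates has $\|M^Tw\|\le L^3\Lambda^{-2}$, contrary to Lemma~\ref{lem:basic}(c). The private positions of this $Y_a$ give $m$ live indices $j\in J$ with
\begin{equation}\label{eq:private}
|(M^Tx)_j|\ge\Lambda^{-2}/(2L).
\end{equation}
In the dense case $\|x\|_\infty<\Lambda^{-5}$, so this is already a contradiction.

In the sparse case, the pigeonhole principle gives $\theta\in[\Lambda^{-4},\Lambda^{-3}]$ such that no $|x_k|$ lies in $(\theta L^{-5},\theta]$. Let $S=\{k:|x_k|>\theta\}$, so that $|S|<s_0$. For every $k$,
\[(M^Tx)_k=y_0\sum_jx_j+\sum_{j\in S:\,(j,k)\text{ visible}}B_{jk}x_j-zx_k\one_{k\in S}+O(\theta L^{-3}).\]
The left side is at most $\Lambda^{-20}$ in modulus when $k\notin J$. By taking $k\notin S\cup J$ with $\deg_S(k)=0$, we see that $y_0\sum_jx_j=O(\theta L^{-3})$. It follows that $U^T(S)\subset J$, and so $\ex(S)<m/3$. It also follows that each $j$ in \eqref{eq:private} either lies in $S$ or has $\deg_S(j)\ge1$. At most $\ex(S)$ elements of $J$ have $\deg_S(j)\ge1$. We will therefore reach a contradiction if we show that $J\cap S$ has at most $2\,\ex(S)$ live elements.

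Call $k$ \emph{exceptional} if it contributes to $\ex(S)$. A live $j\in J\cap S$ starts a strong path with more than $|S|$ vertices. The first vertex of this path outside $S$ is exceptional, since otherwise it would lie in $U^T(S)\setminus J$. Stop the path at the first exceptional vertex after $j$. Its interior vertices then lie outside $J$, and each has exactly one visible in-neighbour in $S$. So we can recover $j$ from the last edge by walking backwards until we meet $J$. The number of visible edges from $S$ to exceptional vertices is at most $2\,\ex(S)$, as required.
\end{proof}

\subsection{Spread vectors cannot avoid the heavy rows}
We now use the fact that $H$ is a random set. It is essential that $\gamma$ does not depend on the density of $H$.

\begin{lemma}\label{lem:nogaps}
Wop the following holds. If $|J|\le\ell$, $\|(M^Tx)_{J^c}\|_\infty\le\Lambda^{-9}$ and $x^*_{\delta n}\ge\Lambda^{-7}$, then $|x_a|\ge\Lambda^{-9}$ for at least $\gamma|H|$ indices $a\in H$.
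\end{lemma}

\begin{proof}
Condition on $k=|H|=\Omega(n)$. We can generate $(A,H)$ as follows. Start with a matrix $A^0$ of iid rows, each with the law of a row of $A$ outside $H$. Choose a uniformly random sequence $b_1,\dots,b_k$ of distinct indices, and overwrite these rows with independent heavy rows.

Wop $z$ is at distance at least $1/L$ from the spectrum of $A^0$. Then $|\det(A^0-zI)|\ge L^{-n}$, so at most $3n/\ell^{16}$ singular values of $A^0-zI$ are below $1/\Lambda$. Condition on such $A^0$ and $z$.

If $x$ is a counterexample, then there is $E\subset[k]$ of size $\lceil\gamma k\rceil$ such that $|x_{b_j}|<\Lambda^{-9}$ for all $j\notin E$. Fix $E$ and $J$, and reveal $b_j$ and the corresponding heavy row for each $j\in E$. Let $N$ be obtained by overwriting only these rows of $A^0$, subtracting $zI$, and setting the columns in $J$ to zero. Then $\|N^Tx\|\le L^2\Lambda^{-9}$.

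Let $W$ be the span of the right-singular vectors of $N^T$ with singular value below $1/\Lambda$. By interlacing, $\dim W\le2\gamma k$. The projection $y$ of $x$ onto $W$ satisfies $\|x-y\|\le L^2\Lambda^{-8}$. Hence, for some fourth root of unity $\omega$, the set
\[\{t\in[n]:\Re(\omega y_t)\ge\Lambda^{-7}/2\}\]
has at least $\delta n/4$ elements and contains no $b_j$ with $j\notin E$.

Identify each $t\in[n]$ with the list of the $t$th coordinates of a basis of $W$. The displayed set is then cut out by a half-space in real dimension at most $4\gamma k$. It contains at least a $\delta/8$ proportion of the indices not yet revealed, and the $b_j$ with $j\notin E$ are a uniform sample from those indices. By Fact~\ref{fact:vc} and a union bound over $E$ and $J$, a counterexample exists with probability at most
\[\exp\big(O(\gamma\log(1/\gamma)k+\ell^2)\big)\,2^{-\delta k/32}=e^{-\Omega(n)}.\qedhere\]
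\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:left}]
Take $x$ and $J$ as in the proof of Lemma~\ref{lem:notshort}. By \eqref{eq:split} we have $\|(M^Tx)_{J^c}\|_\infty\le\Lambda^{-20}$. Lemma~\ref{lem:spread} now gives $x^*_{\delta n}\ge\Lambda^{-7}$, so Lemma~\ref{lem:nogaps} applies.
\end{proof}

\section{Relative anti-concentration}\label{sec:compare}

Here we show that a rich heavy row is much less likely than a light row to lie near a given hyperplane. The proof is a Fourier level set argument in the manner of Hal\'asz \cite{Hal} and \cite{KKS}. The statement is a relative of Kesten's inequality \cite{Kes}.

\begin{lemma}\label{lem:compare}
There is $C=C(m,\delta)$ such that the following holds when $C\le d_+\le n^{1/3}$. Let $\tau>0$, let $w\in\C^n$ have $w^*_{\delta n/3}\ge\tau$, and let $V\subset[n]$ have $|V|\ge\delta n$. Let $(\eps_j)\sim\PP_{d_+}$, and let $j_1,\dots,j_{2m}$ be independent and uniform in $V$. Then for all $y\in\C$,
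\[\PP\Big(\Big|\sum_j\eps_jw_j-y\Big|\le\tau,\ \sum_{j\in V}\eps_j\ge\frac{\delta d_+}2\Big)\le Cd_+^{-1/4}\,\EE\exp\Big(-\tau^{-2}\Big|\sum_{k=1}^{2m}(-1)^kw_{j_k}\Big|^2\Big).\]
\end{lemma}

\begin{proof}
Rescale so that $\tau=1$, and let $\Gamma$ be a standard Gaussian in $\R^2=\C$. All constants in this proof may depend on $m$ and $\delta$. Put
\[\psi(x)=\EE e^{i\langle x,w_{j_1}\rangle},\qquad F(x)=\frac1n\sum_j\big(1-\cos\langle x,w_j\rangle\big).\]
The expectation in the statement is $Z=\EE|\psi(\sqrt2\,\Gamma)|^{2m}$.

Let $N_j$ be iid Poisson variables with mean $\nu=d_+/(n-d_+)$. With probability at least $1/2$ they are all at most $1$, and on this event their conditional law is $\PP_{d_+}$. Put $S=\sum_jN_jw_j$ and $N_V=\sum_{j\in V}N_j$. The Mecke formula gives
\[\EE\big[N_V(N_V-1)\cdots(N_V-2m+1)\one_{|S-y|\le1}\big]=(\nu|V|)^{2m}\,\PP\Big(\Big|S+\sum_kw_{j_k}-y\Big|\le1\Big).\]
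The falling factorial is at least $(\delta d_+/4)^{2m}$ when $N_V\ge\delta d_+/2$, and $\nu|V|\le2d_+$. Since $\one_{|t|\le1}\le e^{1/2}\EE e^{i\langle\Gamma,t\rangle}$, the probability in the lemma is at most
\begin{equation}\label{eq:fourier}
C\,\EE\big[|\psi(\Gamma)|^{2m}e^{-d_+F(\Gamma)}\big]\le C\,\PP(F(\Gamma)\le s)+2Ce^{-\sqrt{d_+}}Z,\qquad s=d_+^{-1/2}.
\end{equation}

We have $\EE F(\Gamma)\ge\delta/8$ and $F\le2$, so there is $x_*$ with $|x_*|=O(1)$ and $F(x_*)\ge\delta/10$. Put $s_1=\delta/(10m)$ and $q=\lfloor\frac13\sqrt{s_1/s}\rfloor$. By continuity, there are points $x_0,\dots,x_{q-1}$ on the segment $[0,x_*]$ with $\sqrt{F(x_k)}=3k\sqrt s$. The function $\sqrt F$ is even and subadditive. Hence the translates $x_k+\{F\le s\}$ are disjoint subsets of $\{F\le s_1\}$.

On $\{F\le s_1\}$ we have $\Re\psi\ge1-F/\delta\ge1-1/(10m)$, and so $|\psi|^{2m}\ge1/2$. Also, the density of $\Gamma$ at $x$ is at most $2e^{|x_*|^2/2}$ times the density of $\sqrt2\,\Gamma$ at $x+x_k$. Therefore $q\,\PP(F(\Gamma)\le s)=O(Z)$. As $q=\Omega(d_+^{1/4})$, the result follows from \eqref{eq:fourier}.
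\end{proof}

\section{A step in the swapping process}\label{sec:swap}

Put $\tau_i=\Lambda^{10i}\tau_0$ and $\kappa_i=\Lambda^{-10i-1}$, and define
\[\cB_i=\big\{\sigma_n(M_i)\le\tau_i\big\}\cap\big\{\|M_iw\|\ge\kappa_i\|w\|\text{ for all short }w\big\}.\]
Note that $\tau_i\le\Lambda^{-30\ell}$ and $\kappa_i\ge\Lambda^{-11\ell}$ for $i\le\ell$. The next lemma says that each exchange makes $\cB_i$ much more likely.

\begin{lemma}\label{lem:swap}
If $i+1\le\ell/(2m)$, then $\PP(\cB_i)\le e^{-3mK}\PP(\cB_{i+1})+2n^{-K}$.
\end{lemma}

\begin{proof}
Write $a=a_{i+1}$. Let $X$ be row $a$ of $M$, and let $M'$ be $M_i$ with row $a$ deleted. Let $v$ be a unit vector in $\ker M'$, chosen as a measurable function of $M'$. Let $\cG$ be the event that
\begin{equation}\label{eq:G}
\|M'w\|\ge\kappa_{i+1}\|w\|\text{ for all short }w,\qquad\text{and}\qquad v^*_{\delta n}\ge L\tau_{i+1}.
\end{equation}
Put $\tau=\tau_{i+1}/n$, and let $\cE$ be the event that the conclusions of Lemmas~\ref{lem:basic}, \ref{lem:spread} and~\ref{lem:left} hold. We first claim that
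\begin{equation}\label{eq:claim}
\PP(\cB_i\cap\cE)\le(2/\gamma)\,\PP\big(\cG,\ a\text{ is rich},\ |X\cdot v|\le\tau\big).
\end{equation}

The event $\cB_i\cap\cE$ is determined before $a_{i+1}$ is chosen. On this event, pick $u$ with $\|u\|_\infty=1$ and $\|M_i^Tu\|\le\sqrt n\tau_i$. With conditional probability at least $\gamma/2$, the index $a$ is rich and has $|u_a|\ge\Lambda^{-9}$. Assume that this happens. Expanding $u^TM_iw$ for a unit vector $w$ gives
\begin{equation}\label{eq:row}
|X\cdot w|\le\sqrt n\Lambda^9\big(\tau_i+\|M'w\|\big).
\end{equation}
Taking $w=v$ shows that $|X\cdot v|\le\tau$. If $w$ is short then $\kappa_i\le\|M'w\|+|X\cdot w|$, so \eqref{eq:row} also gives the first part of \eqref{eq:G}.

Apply that part to the restriction of $v$ to its $s_0$ largest coordinates. Since $M'v=0$, we get $v^*_{s_0}\ge\kappa_{i+1}/L^3$. Now $Mv$ vanishes outside $\{a_1,\dots,a_{i+1}\}$, so Lemma~\ref{lem:spread} gives the second part of \eqref{eq:G}. This proves \eqref{eq:claim}.

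Given $T$, $H$ and the ordering, the variables $(\zeta_{aj})_j$ are independent of $M'$. Let $\cG'$ be the event that $\cG$ holds and that $|\zeta_{aj}v_j|\ge\tau$ for at least $\delta n/3$ indices $j$. Chernoff's inequality gives $\PP(\cG\setminus\cG')=e^{-\Omega(n)}$.

Now condition on everything except the pattern of row $a$ and the positions of $Y_a$. This determines $\cG'$, $v$ and $V_a$, and the pattern has law $\QQ\le2\PP_{d_+}$. Lemma~\ref{lem:compare} with $w_j=\zeta_{aj}v_j$ yields
\[\PP\big(\cG',\ a\text{ is rich},\ |X\cdot v|\le\tau\big)\le2Cd_1^{-1/4}\Big(\PP\big(\cG',\ |Y_a\cdot v|\le\tau_{i+1}\big)+e^{-n^2}\Big).\]
The matrix $M_{i+1}$ consists of $M'$ and the row $Y_a$, so the event on the right implies $\cB_{i+1}$. It remains to choose $d_1$ with $4Cd_1^{-1/4}/\gamma\le e^{-3mK}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsv}]
Applying Lemma~\ref{lem:swap} a total of $\lfloor\ell/(2m)\rfloor$ times gives $\PP(\cB_0)=O(n^{-K})$. By Lemma~\ref{lem:basic}(c), it follows that $\PP(\sigma_n(M)\le\tau_0)=O(n^{-K})$. Finally, $\log(1/\tau_0)\le e^{O((\log\ell)^3)}$ and $K$ was arbitrary.
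\end{proof}

\section{Completing the proof of convergence}\label{sec:complete}

From now on we work under the hypotheses of Theorem~\ref{thm:main}, and we release the notation particular to Sections~\ref{sec:prelim}--\ref{sec:swap}. Define
\[\chi=\xi-\EE\big[\xi\,\big|\,|\xi|\le1\big],\qquad\Psi_n(\lambda)=n\,\EE\big(1-e^{-\lambda|\chi|^2}\big).\]
Let $B$ be the correspondingly centred matrix, so that $A-B$ has rank at most one. The function $\Psi_n$ is increasing, concave and subadditive. The following routine lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:centre}
We have $\Psi_n\to\Psi$ locally uniformly, and $\Psi_n(\lambda)\le C(\lambda+\lambda^\alpha)$. Moreover, $\liminf_nn(1-Q(\xi,1/n))\ge d_\infty$.
\end{lemma}

In particular $n\PP(|\xi|>t)=O(t^{-2\alpha})$ for $t\ge1$. Conditioning every entry on $|\xi|\le e^{(\log n)^2}$ therefore changes the law of $A$ by $n^{-\omega(1)}$ in total variation, and it preserves our hypotheses. We assume this bound from now on.

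We need two statements about expectations, which we prove in the next two sections.

\begin{lemma}\label{lem:conv}
For $r>0$ and $0<\eta\le1$, equation \eqref{eq:rde} has a unique solution. For $z\ne0$ we have $2z\,\partial_z\EE f_\eta(z)\to F_\eta(|z|^2)$ as $n\to\infty$. If $d_\infty\le1$, then $F_\eta(r)\to1$ as $\eta\to0$.
\end{lemma}

\begin{lemma}\label{lem:edge}
Suppose that $d_\infty>1$, and let $\cK\subset\C\setminus\{0\}$ be compact. There are $c,C>0$ such that, for $z\in\cK$ and $n^{-c}\le\eta\le1$,
\[\nu_z(\eta):=\EE\,\frac1n\sum_i\frac{\eta^2}{\eta^2+\sigma_i(A-zI)^2}\le C\eta^c.\]
\end{lemma}

\begin{proof}[Proof of the convergence in Theorem~\ref{thm:main}]
Let $z$ be bounded and $0<\eta\le1$. By interlacing, changing one row of $A$, or replacing $A$ by $B$, changes $f_\eta(z)$ by
\begin{equation}\label{eq:lip}
O\big((\ell^2+\log(1/\eta))/n\big).
\end{equation}
Let $\bar f_\eta(\rho)$ be the average of $f_\eta$ over $|z|=\rho$. By Jensen's formula,
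\begin{equation}\label{eq:jensen}
\int\log_+(|z|/\rho)\,d\mu_A(z)=\bar f_0(\rho)-\log\rho\le\bar f_\eta(\rho)-\log\rho.
\end{equation}
If $B_1$ is a row of $B$, then $\PP(\|B_1\|^2>t)\le2\Psi_n(1/t)=O(t^{-\alpha})$ for $t\ge1$. So Hadamard's inequality gives
\begin{equation}\label{eq:hadamard}
\limsup_n\EE\bar f_\eta(R)-\log R\le\limsup_n\EE\log\Big(1+\frac{1+\|B_1\|}R\Big)=o_{R\to\infty}(1).
\end{equation}
In particular, the measures $\EE\mu_A$ are tight. Since $|\partial_zf_\eta|\le1/\eta$, Lemma~\ref{lem:conv} and bounded convergence also show that
\begin{equation}\label{eq:radial}
\rho\,\frac{d}{d\rho}\EE\bar f_\eta(\rho)\to F_\eta(\rho^2).
\end{equation}

Suppose first that $d_\infty\le1$. Integrate \eqref{eq:radial} from $\rho$ to $R$ and use \eqref{eq:hadamard}. Taking $R$ large and then $\eta$ small, we make $\limsup_n\EE\bar f_\eta(\rho)-\log\rho$ as small as we please. By \eqref{eq:lip} and McDiarmid's inequality, the left side of \eqref{eq:jensen} is then wop smaller than any given positive constant. As $\rho$ is arbitrary, $\mu_A$ converges strongly to $\delta_0$, in agreement with \eqref{eq:formula}.

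Now suppose that $d_\infty>1$. Let $\varphi$ be smooth, compactly supported and constant near $0$, and let $\cK$ be the support of $\nabla\varphi$. Put $I_\eta=(2\pi)^{-1}\int f_\eta\,\Delta\varphi$, so that $I_0=\int\varphi\,d\mu_A$. Take $c\le1/2$ from Lemma~\ref{lem:edge} and set $\eta_*=\exp(-n^{c^2/2})$.

By Theorem~\ref{thm:lsv} and Markov's inequality, the set of $z\in\cK$ with $\sigma_n(A-zI)<n\eta_*$ has area at most $1/n$ wop. Outside this set, $0\le f_{\eta_*}-f_0\le n^{-2}$. We also have $|f_{\eta_*}|=O(n^{1/4})$. Writing $f_0$ in terms of eigenvalues gives $\|f_0\|_{L^2(\cK)}=O(\ell^2)$. By the Cauchy--Schwarz inequality, $I_0-I_{\eta_*}=o(1)$ wop. By \eqref{eq:lip} and McDiarmid's inequality, $I_{\eta_*}-\EE I_{\eta_*}=o(1)$ wop.

Next fix $\eta$. Since $\nu_z$ is increasing, for $z\in\cK$ we have
\[0\le\EE\big(f_\eta(z)-f_{\eta_*}(z)\big)=\int_{\eta_*}^\eta\nu_z(s)\frac{ds}s=O\big(\eta^c+n^{-c^2/2}\big).\]
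By \eqref{eq:radial} and the subharmonicity of $f_\eta$, the function $F_\eta$ is non-decreasing. Let $\mu_\eta$ be the rotation invariant sub-probability measure under which $|z|^2$ has distribution function $F_\eta$. Then
\[\EE I_\eta=-\frac2\pi\int\partial_{\bar z}\varphi\;\partial_z\EE f_\eta\longrightarrow-\frac1\pi\int\partial_{\bar z}\varphi\,\frac{F_\eta(|z|^2)}z=\int\varphi\,d\mu_\eta.\]
Altogether, for each fixed $\eta$ we have $|\int\varphi\,d\mu_A-\int\varphi\,d\mu_\eta|=O(\eta^c)$ wop.

Our test functions are uniformly dense in $C_c(\C)$. So $\mu_\eta$ has a vague limit $\mu_D$ as $\eta\to0$, and $\int\varphi\,d\mu_A$ is wop within any given distance of $\int\varphi\,d\mu_D$ for each $\varphi\in C_c(\C)$. The tightness of $\EE\mu_A$ shows that $\mu_D$ has mass $1$. Hence the same holds for all bounded continuous $\varphi$, and \eqref{eq:formula} follows.
\end{proof}

\section{Proof of Lemma~\ref{lem:conv}: the resolvent equation}\label{sec:conv}

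Let $N=B-zI$, $r=|z|^2>0$ and $0<\eta\le1$, and define
\[G=\begin{pmatrix}-i\eta&N\\N^*&-i\eta\end{pmatrix}^{-1},\qquad G_{jj}=ig_j,\qquad G_{n+j,n+j}=ih_j.\]
Thus $h_j=\eta((N^*N+\eta^2)^{-1})_{jj}\in(0,1/\eta]$. By symmetry and transposition, all the $g_j$ and $h_j$ have a common law $\cP_n$. A perturbation of bounded rank changes $G$ by $O(1/\eta)$ in trace norm. Consequently
\begin{equation}\label{eq:trace}
\nu_z(\eta)=\eta\,\EE h_n+O(1/n),\qquad2\,\partial_z\EE f_\eta(z)=-\EE G_{2n,n}+O(1/(n\eta)).
\end{equation}

Let $a,b$ be independent copies of $\eta+\sum_kw_kh^{(k)}$. Here the number of terms is Poisson with mean $n$, the $w_k$ are copies of $w=|\chi|^2$, the $h^{(k)}$ have law $\cP_n$, and all of these are independent. With $h\sim\cP_n$ we have
\begin{equation}\label{eq:Phi}
\EE e^{-\lambda a}=e^{-\Phi(\lambda)},\qquad\Phi(\lambda)=\lambda\eta+\EE\Psi_n(\lambda h).
\end{equation}

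\begin{lemma}\label{lem:rde}
There is a coupling in which
\[\EE\Big|h_n-\frac a{r+ab}\Big|+\EE\Big|G_{2n,n}+\frac{\bar z}{r+ab}\Big|=O(n^{-\alpha/4}\eta^{-3}).\]
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be the last row and column of $B$, without the diagonal entry. Use primes for quantities belonging to the leading minor of size $n-1$. By the Schur complement formula, the block of $G$ on the indices $n,2n$ is the inverse of
\[-\begin{pmatrix}ia'&z\\\bar z&ib'\end{pmatrix}+E,\qquad a'=\eta+\sum_j|X_j|^2h'_j,\quad b'=\eta+\sum_j|Y_j|^2g'_j.\]
The error $E$ consists of $B_{nn}$, the off-diagonal parts of quadratic forms in $X$ and in $Y$, and bilinear forms in $X,Y$. The matrices of these forms are blocks of $G'$.

With probability $1-O(n^{-\alpha/4})$, the vectors $X$ and $Y$ are unchanged if we replace $\chi$ by $\chi\one_{|\xi|\le n^{1/8}}$. This variable has mean $O(n^{-7/8})$ and second moment $O(n^{-3/4})$. As $\|G'\|\le1/\eta$, each truncated form has $L^2$ norm $O(n^{-1/4}/\eta)$. Also $\EE\min(1,|B_{nn}|)=O(n^{-1/2})$. So $\EE\min(1,\|E\|)=O(n^{-\alpha/4}/\eta)$.

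Let $\phi$ be $1$-Lipschitz. The trace norm bound and the Efron--Stein inequality show that the average of the $\phi(h_j')$ is within $O(n^{-1/2}/\eta)$ of $\int\phi\,d\cP_n$ in $L^1$. Up to an additive constant and an error $1/(q\eta)$, every $1$-Lipschitz function on $[0,1/\eta]$ is a combination of $q$ fixed $1$-Lipschitz ramps with coefficients in $[-1,1]$. Take $q=\lceil n^{1/4}\rceil$. We find that the expected Wasserstein distance from $\cP_n$ to the empirical law of the $h'_j$ is $O(n^{-1/4}/\eta)$. The same is true of an independent iid sample of size $n-1$ from $\cP_n$.

Match that sample with the $h_j'$ in increasing order, and substitute it into $a'$ to obtain $a''$. Since $X$ is iid and independent of the matching, the conditional law of $a''$ given $G'$ is that of $\eta+\sum_{k<n}w_kh^{(k)}$. We have $n\EE\min(1,wt)\le2\Psi_n(t)$, so concavity gives
\[\EE\min(1,|a'-a''|)\le2\Psi_n\big(O(n^{-1/4}/\eta)\big)=O(n^{-\alpha/4}/\eta).\]
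Treating $b'$ in the same way, with a fresh sample, produces an independent copy of $a''$. Passing to a Poisson number of terms adds or removes $O(\sqrt n)$ terms on average, at a further cost of $O(n^{-1/2}/\eta)$.

Finally, our block of $G$ and the matrix
\[-\begin{pmatrix}ia&z\\\bar z&ib\end{pmatrix}^{-1}=\frac1{r+ab}\begin{pmatrix}ib&-z\\-\bar z&ia\end{pmatrix}\]
both have norm at most $1/\eta$. If their inverses differ by $t$ in norm, then they differ by at most $2\eta^{-2}\min(1,t)$. The lemma follows.
\end{proof}

The uniqueness argument below is of a kind familiar from the cavity method for matchings; see for example \cite{Sal}.

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
By Lemmas~\ref{lem:centre} and~\ref{lem:rde}, every limit point of $\cP_n$ solves \eqref{eq:rde}. Once uniqueness is known, the convergence of $\partial_z\EE f_\eta$ follows from \eqref{eq:trace} and Lemma~\ref{lem:rde}.

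For a law $\cP$ on $[0,1/\eta]$, the variable $a$ in \eqref{eq:rde} can be realised as
\begin{equation}\label{eq:poisson}
a(\cP)=\eta+\sigma^2\EE h+\sum_kw_kh^{(k)},
\end{equation}
where $(w_k)$ is a Poisson process of intensity $\Pi$ and $h,h^{(k)}$ are iid with law $\cP$. Let $\cT(\cP,\cP')$ be the law of $a/(r+ab)$ for independent $a=a(\cP)$ and $b=a(\cP')$. This map is weakly continuous. In the stochastic order it increases with $\cP$ and decreases with $\cP'$. Iterating from the two extreme point masses, we obtain laws $\cP^\pm=\cT(\cP^\pm,\cP^\mp)$ between which every solution lies.

Differentiating the Laplace transform gives $\EE(a-\eta)e^{-\lambda a}=\EE[h\Psi'(\lambda h)]\,\EE e^{-\lambda a}$. Multiply by $\EE e^{-\lambda r/b}$ and integrate over $\lambda>0$. This yields
\[\EE\frac{(a-\eta)b}{r+ab}=\EE\,\Theta\Big(h\cdot\frac b{r+ab}\Big),\qquad\Theta(x)=\int_0^\infty\Psi(ux)e^{-u}du,\]
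where $h\sim\cP$ is independent of $a,b$. So, for independent $a^\pm=a(\cP^\pm)$ and $h^\pm\sim\cP^\pm$,
\[\EE\frac{a^+a^-}{r+a^+a^-}-\eta\,\EE h^\mp=\EE\,\Theta(h^+h^-)\]
for both signs. Thus $\EE h^+=\EE h^-$, and hence $\cP^+=\cP^-$.

Lastly, suppose that $d_\infty\le1$. Let $a_0\in[0,\infty]$ be a subsequential limit in law of $a$ as $\eta\to0$, and put $y=\PP(a_0>0)$. Since $a/(r+ab)\le a/r$, we have $-\log\EE e^{-\lambda a_0}\le\EE\Psi(\lambda a_0/r)\le y$. Letting $\lambda\to\infty$ gives $-\log(1-y)\le y$. So $y=0$, and $F_\eta(r)\to1$.
\end{proof}

\section{Proof of Lemma~\ref{lem:edge}: counting small singular values}\label{sec:edge}

We use the finite $n$ variables $a,b,h$ of \eqref{eq:Phi}, and write $\hat h=a/(r+ab)$. Let $z\in\cK$ and $n^{-c}\le\eta\le1/2$; larger $\eta$ need no argument. If $c$ is small, Lemma~\ref{lem:rde} gives a coupling with
\begin{equation}\label{eq:close}
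\EE|h-\hat h|\le\eta^{6/\alpha}.
\end{equation}
We first show that $a$ is tight, uniformly in $\eta$. This does not require $d_\infty>1$. The computation is modelled on the Bethe entropy of a random matching.

\begin{lemma}\label{lem:tight}
For $t\ge2$ we have $\PP(a>t)\le C(\log t)^{-1/3}$.
\end{lemma}

\begin{proof}
Put $\Theta_n(x)=n\EE\frac{wx}{1+wx}\le\Psi_n(x)$ and $\Xi(x,y)=\Theta_n(xy)\log(x/y)$. Since $x\Theta_n'(x)\le\Theta_n(x)$, on $(0,1/\eta]^2$ we have $|\partial_y\Xi|\le C\eta^{-3}y^{\alpha/2-1}$. Thus $\Xi$ is bounded there, and it is $(\alpha/2)$-H\"older in $y$ with constant $C\eta^{-3}$. By antisymmetry, $\Xi$ has mean zero at two independent copies of $h$. Let $g=b/(r+ab)$, which has the law of $\hat h$, and take $h$ independent of $g$. Then \eqref{eq:close} gives $\EE\,\Xi(h,g)\le C$.

Write $a=\eta+\sum_kx_k$ with $x_k=w_kh^{(k)}$, discarding zero terms, and put $p_k=x_kg$. Then $\sum_kp_k=(a-\eta)g\le1$. Removing $x_k$ from $a$ turns $g$ into $g^{(k)}=g/(1-p_k)$, and $p_k=x_kg^{(k)}/(1+x_kg^{(k)})$. So the Mecke formula gives
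\[\EE\,\Xi(h,g)=\EE\sum_kp_k\log\frac{h^{(k)}}{g^{(k)}}=\EE\sum_kp_k\Big(\log\frac{p_k}{w_k}+\log(1-p_k)-2\log g\Big).\]

We bound the three parts from below. By the log-sum inequality, the first is at least $-1-\EE\log(1+\sum_kw_k)\ge-C$. Let $a_-$ be $a$ with its largest term $x_k$ removed, if it has one. The second part is at least
\[\EE\log(1-\max_kp_k)=\EE\log(r+a_-b)-\EE\log(r+ab).\]
The third part is $\EE(2\eta g\log g-2ag\log g)$. By the symmetry between $a$ and $b$, it is at least
\[-1+\EE\frac{ab}{r+ab}\log\frac{(r+ab)^2}{ab}\ge-1+\EE\frac{ab}{r+ab}\log(r+ab)\ge\EE\log(r+ab)-C.\]
Adding these bounds, we conclude that $\EE\log(1+a_-b/r)\le C$.

Split the Poisson sum into two iid halves. Then $a_-$ is at least the smaller half, so $\PP(a_->t)\ge\PP(a>3t)^2/4$ for $t\ge1$. Therefore $\PP(a>3t)^3\le4\PP(a_-b>t)\le C/\log t$ for $t\ge2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
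By \eqref{eq:trace} it suffices to bound $\eta\,\EE h$, and we may assume that $\eta$ is smaller than any fixed constant. Put $\rho=1-1/d_\infty$ if $d_\infty$ is finite, and $\rho=1/2$ otherwise. Since $xe^{1-x}<1$ for $x>1$,
\begin{equation}\label{eq:rho}
1-e^{-\rho d_\infty}>\rho\qquad\text{and}\qquad q:=\lim_{R\to\infty}\Psi(R)e^{-\rho\Psi(R)}<1.
\end{equation}
Let $u(\lambda)=\EE\min(1,\lambda h)$. By concavity,
\begin{equation}\label{eq:concave}
\Phi(x\lambda)\ge\Psi_n(x)\,u(\lambda)\qquad\text{for all }x,\lambda>0.
\end{equation}

\emph{Step 1: either $\eta\,\EE h\le\eta^{c'}$ for a fixed $c'>0$, or $u(\eta^{-1/4})\ge\rho$.}
We have $1/\hat h=b+r/a$. So if $b\le\lambda$, then $\min(1,(1+r)\lambda\hat h)\ge\min(1,\lambda a)\ge1-e^{-\lambda a}$. Let $R$ be a large constant and $R'=R\max_{z\in\cK}(1+r)$. For $1\le\lambda\le1/\eta$, \eqref{eq:close} and \eqref{eq:concave} give
\[u(R'\lambda)\ge\PP(b\le R)\big(1-e^{-\Psi_n(R)u(\lambda)}\big)-R'\eta^5.\]
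By Lemma~\ref{lem:tight}, \eqref{eq:rho} and concavity, the first term on the right is at least $(1+2c'')\min(\rho,u(\lambda))$ for some constant $c''>0$. Hence
\[u(R'\lambda)\ge(1+c'')\min(\rho,u(\lambda))\qquad\text{whenever }u(\lambda)\ge\eta.\]
Iterating this from $u(1)\ge\eta\,\EE h$ proves the claim.

\emph{Step 2: the second alternative gives a polynomial tail for $a$.}
Suppose that $u(\eta^{-1/4})\ge\rho$. Put $\kappa=\eta^{1/24}$ and let $\lambda\le\eta^{1/3}$. By Markov's inequality and \eqref{eq:concave}, for all $x>0$,
\[\PP(b<\lambda/x)\le e^{\kappa-\Phi(\kappa x/\lambda)}\le e^{\kappa-\rho\Psi_n(x/\kappa)}.\]
Let $0<\theta\le\alpha/2$ and $S=\sup_{t>0}t^\theta\PP(a>t)$. This is finite because $\PP(a>t)\le2\Phi(1/t)$. Since $\hat h\le\min(a/r,1/b)$ and $a,b$ are independent,
\[\EE\Psi_n(\lambda\hat h)=\int_0^\infty\PP(\hat h>x/\lambda)\,d\Psi_n(x)\le S(\lambda/r)^\theta e^\kappa Z,\qquad Z=\int_0^\infty x^{-\theta}e^{-\rho\Psi_n(x/\kappa)}\,d\Psi_n(x).\]
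For constants $\eps<1<R_1$, split the integral $Z$ at $\eps$ and $R_1$. Once $\kappa\le\eps/R_1$, we get
\[Z\le C\eps^{\alpha/2}+\eps^{-\theta}\Psi_n(R_1)e^{-\rho\Psi_n(R_1)}+R_1^{-\theta}/\rho,\]
where $C$ does not depend on $\theta$.

For any $k>0$ we have $(1-e^{-k})\PP(a>t)\le\Phi(k/t)$. By \eqref{eq:close}, we also have $\Phi(\lambda)\le C\lambda^\alpha+\EE\Psi_n(\lambda\hat h)$. Thus, for $t\ge k\eta^{-1/3}$,
\[t^\theta\PP(a>t)\le O_k(1)+\frac{(k/r)^\theta e^\kappa Z}{1-e^{-k}}\,S.\]
Choose $k$ large and $\eps$ small, then $\theta$ small, and then $R_1$ large. Since $q<1$, the coefficient of $S$ is at most a constant less than $1$ for small $\eta$ and large $n$. For $t\le k\eta^{-1/3}$ we simply use $\PP(a>t)\le1$. It follows that $S=O(\eta^{-\theta/3})$.

Finally, $\hat h\le\min(1/\eta,a/r)$, and so
\[\eta\,\EE h\le2\eta^{1/2}+\PP(a>r\eta^{-1/2})=O(\eta^{\theta/6}).\qedhere\]
\end{proof}

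\section{Identifying the circular law}\label{sec:circ}

We now prove the last assertion of Theorem~\ref{thm:main}. In this section $a,b,h$ solve the limiting equation \eqref{eq:rde}, and $\Phi(\lambda)=\lambda\eta+\EE\Psi(\lambda h)$.

If $\Pi=0$, then $a=b$ is the constant satisfying $a=\eta+\sigma^2a/(r+a^2)$. As $\eta\to0$ we get $r+a^2\to\max(r,\sigma^2)$, so $\mu_D$ is uniform on the disc of radius $\sigma$. Since $D=\sqrt2$ means that $\Pi=0$ and $\sigma=1$, it remains to prove the following.

\begin{lemma}
If $\mu_D$ is the circular law, then $\Pi=0$.
\end{lemma}

\begin{proof}
We know that $d_\infty>1$ and that $F_\eta(r)\to\min(r,1)$ as $\eta\to0$. We first work outside the unit disc to find $\theta\in(0,1]$ such that, for all $r$ and $\eta$,
\begin{equation}\label{eq:theta}
\EE a^\theta\le\eta^\theta+\EE h^\theta.
\end{equation}

Fix $1<r<r'$ and let $\eta\to0$. Then $a\to0$ in probability, so we can choose $t=t(\eta)\to\infty$ with $\Phi(e^{3t})\to0$. When $b\le r'-r$ we have $a/(r+ab)\ge\min(a,1)/r'$. Also $1-e^{-s\min(a,1)}\ge(1-e^{-s})(1-e^{-sa})$ for $s>0$. Hence, for fixed $w>0$ and uniformly for $\lambda\in[e^t,e^{2t}]$,
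\[\EE(1-e^{-\lambda wh})\ge(1-o(1))\,\Phi(\lambda w/r').\]
For any $w_0>0$, the measure $\Pi'=\Pi+\sigma^2w_0^{-1}\delta_{w_0}$ satisfies
\begin{equation}\label{eq:super}
1\ge\int\frac{\EE(1-e^{-\lambda wh})}{\Phi(\lambda)}\,\Pi'(dw).
\end{equation}

The function $v(s)=\log\Phi(e^s)$ is increasing and $1$-Lipschitz. Pass to a subsequence on which $(v(2t)-v(t))/t\to\theta\in[0,1]$. The average of $v(s+\log(w/r'))-v(s)$ over $s\in[t,2t]$ then tends to $\theta\log(w/r')$. Average \eqref{eq:super} over $\log\lambda\in[t,2t]$, and apply Jensen's inequality and Fatou's lemma. This gives $\int(w/r')^\theta\,\Pi'(dw)\le1$. Letting $r'\to1$ along a further subsequence, we obtain $\theta\in[0,1]$ with
\[\sigma^2w_0^{\theta-1}+\int w^\theta\,\Pi(dw)\le1\qquad\text{for all }w_0>0.\]
So $\theta=1$ if $\sigma>0$, and $\theta>0$ in any case because $d_\infty>1$. Now \eqref{eq:theta} follows from \eqref{eq:poisson} and the subadditivity of $x^\theta$.

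Next take $r=1/2$ and put $\phi(x)=\EE(r+xb)^{-\theta}$. By Jensen's inequality, $\EE\phi(a)\le(F_\eta(r)/r)^\theta\to1$. Also $\EE h^\theta=\EE a^\theta\phi(a)$. So \eqref{eq:theta} gives
\begin{equation}\label{eq:cov}
\tfrac12\EE(a^\theta-b^\theta)(\phi(b)-\phi(a))=\EE a^\theta\,\EE\phi(a)-\EE h^\theta\le o(1+\EE a^\theta).
\end{equation}
The integrand on the left is non-negative. Letting $n\to\infty$ in Lemma~\ref{lem:tight} shows that $a$ is tight, so $a$ has a finite limit in law along some sequence $\eta\to0$.

Suppose that this limit is not constant. Then there are $0<x<y$ such that $\PP(a<x)$, $\PP(a>y)$ and $\phi(x)-\phi(y)$ are all bounded away from $0$. The left side of \eqref{eq:cov} is then at least $c\,\EE(a^\theta-x^\theta)\one_{a>y}\ge c'(1+\EE a^\theta)$, a contradiction.

So $a$ tends to a constant, which is positive because $F_\eta(1/2)\to1/2$. Hence $h$ also tends to a positive constant. If $\Pi((\eps,\infty))>0$ for some $\eps>0$, then the terms of \eqref{eq:poisson} with $w_k>\eps$ form an independent summand of $a$ with a non-constant limit. This is impossible, so $\Pi=0$.
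\end{proof}

\appendix

\section{Deferred proofs}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Put $t_0=e^{-\ell^2}$, $t_{k+1}=t_k^{\ell^{18}}$ and $k_*=\lceil(\log\ell)^2\rceil$. We will write the law of $\xi$ as $(1-d/n)\nu_0+(d/n)\nu_1$, take independent $\xi^0\sim\nu_0$ and $\xi^1\sim\nu_1$, and set $\zeta=\xi^1-\xi^0$.

Suppose that $n(1-Q(\xi,t_{k_*}))\ge\ell^3$. Put $d=\ell^3$ and $L=2/t_{k_*}$. If $Q(\xi,1/L)\le1/2$, let $\nu_0$ and $\nu_1$ both be the law of $\xi$. Otherwise, choose $y$ with $\PP(|\xi-y|\le1/L)>1/2$. The event $|\xi-y|>2/L$ has probability at least $d/n$, so we may let $\nu_1$ be the law of $\xi$ conditioned on it. Either way $\PP(|\zeta|\ge1/L)\ge1/2$, and we are in the dense case.

In the remaining situation there is $y_0$ with $n\PP(|\xi-y_0|>t_{k_*})<\ell^3$. For $k\le k_*$, the numbers $N_k=n\PP(|\xi-y_0|>t_k)$ are non-decreasing and lie in $[1+\beta,\ell^3]$. So $N_{k+1}\le\ell^{3/k_*}N_k=(1+o(1))N_k$ for some $k<k_*$. Put $d=N_k$ and $L=2/t_k$. Let $\nu_1$ and $\nu_0$ be the law of $\xi$ conditioned on $|\xi-y_0|>t_k$ and on its complement. Then $|\xi^0-y_0|\le t_{k+1}$ with probability $1-o(1)$, and in that event $|\zeta|\ge1/L$. Since $t_{k+1}\le\tau_0\le t_k$, we are in the sparse case.
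\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
By Chernoff's inequality, wop $|H|\ge\beta\pi_0n/16$ and $|T|\le\beta n/4$. In the sparse case, the strong edges outside $T$ then form a binomial random digraph of mean degree at least $1+\beta/2$. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that such a digraph contains a directed path of length $\Omega_\beta(n)$ with probability $1-o(1)$.

So the largest number of vertex-disjoint directed paths on $2s_0$ vertices has mean $\Omega_\beta(n/s_0)$. This number changes by at most $1$ when one row is changed. By McDiarmid's inequality it is $\Omega_\beta(n/s_0)$ wop. The first $s_0$ vertices of each path are live. Thus, in both cases, there are wop at least $3\delta n$ live indices. The $\zeta_{aj}$ are independent of the live set, so Chernoff's inequality completes the proof of (a).

Given the sets $V_a$, the elements of $H$ fail to be rich independently, each with probability at most $2e^{-\delta d_1/8}\le\gamma/4$. This gives (b).

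For (c), the principal $s_0\times s_0$ submatrices of $A$ have at most $s_0n^{s_0}$ eigenvalues in total. So wop $z$ is at distance at least $n^{-\ell^8}$ from all of them, and $|z|\ge1/L$. Each principal $s_0\times s_0$ submatrix of $M$ then has determinant at least $n^{-\ell^{16}}$ in modulus. Its least singular value is therefore at least $n^{-\ell^{16}}L^{-2\ell^8}\ge1/\Lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Part (a) follows from Chernoff's inequality. In (b), each row has a visible entry in $S$ with probability at most $3c_0$. So (b) fails with probability at most $4^n(3c_0)^{n/2}$, which is exponentially small for small $c_0$.

For (c), fix $S$ of size $s$. Rows belong to $U(S)$ independently. A row in $S$ fails to belong with probability at most $(1+o(1))sd/n$. A row outside $S$ belongs with probability at least $(1-2c_0)sd/n$. Hence
\[\EE\,n^{-|U(S)|}\le\big((1+o(1))sd/n\big)^se^{-(1-4c_0)sd}.\]
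By Markov's inequality and a union bound, (c) fails at size $s$ with probability at most
\[\big((1+o(1))\,de^{1-(1-4c_0)d}\big)^s.\]
For small $c_0$ this is at most $e^{-c_0s}$, uniformly in $d\ge1+\beta$. Now sum over $s\ge\ell^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:centre}]
Let $\xi'$ be an independent copy of $\xi$, and put $\tilde\xi=\xi-\xi'$ and $\tilde\Psi_n(\lambda)=n\EE(1-e^{-\lambda|\tilde\xi|^2})$. Then
\[(1-\tilde\Psi_n(\lambda)/n)^n=\EE e^{-\lambda D_n^2}\ge1-C\lambda^\alpha.\]
So $\tilde\Psi_n\to2\Psi$ and, by concavity, $\tilde\Psi_n(\lambda)\le C(\lambda+\lambda^\alpha)$.

Recall that $\xi\to0$ in probability. Restricting $\tilde\Psi_n(1)$ to the event $|\xi|,|\xi'|\le1$ shows that $\EE|\chi|^2\one_{|\xi|\le1}=O(1/n)$. When $|\xi|>1$ and $|\xi'|\le1/2$, we have $|\tilde\xi|\ge\max(1/2,|\chi|/4)$. Hence $\PP(|\xi|>1)=O(1/n)$ and $\Psi_n(\lambda)\le C\lambda+2\tilde\Psi_n(16\lambda)$.

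Let $\phi$ be the characteristic function of $\chi$. Since $\EE\chi\one_{|\xi|\le1}=0$, these bounds give $|1-\phi(x)|\le C(1+|x|^2)/n$. With $\Gamma$ a standard Gaussian in $\R^2$, we have
\[2\Psi_n(\lambda)-\tilde\Psi_n(\lambda)=n\,\EE\big|1-\phi(\sqrt{2\lambda}\,\Gamma)\big|^2\to0.\]
So $\Psi_n\to\Psi$, and the convergence is locally uniform by monotonicity. As a limit of Bernstein functions with $\Psi(0+)=0$, the function $\Psi$ has the form \eqref{eq:Psi}. Finally,
\[\tilde\Psi_n(\lambda)\le4\lambda/n+n\PP(|\tilde\xi|>2/n)\le4\lambda/n+2n\big(1-Q(\xi,1/n)\big).\]
Letting $n\to\infty$ and then $\lambda\to\infty$ gives the last claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor} and Theorem~\ref{thm:sparse}]
In (a) we have $\EE D_n^2=n\EE|\tilde\xi|^2\to2$. So $D_n\to\sqrt2$ in probability if and only if
\[n\EE\big(\lambda|\tilde\xi|^2-1+e^{-\lambda|\tilde\xi|^2}\big)\to0\qquad\text{for all }\lambda>0.\]
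Since $x-1+e^{-x}$ is comparable to $\min(x,x^2)$, this is Lindeberg's condition for $\tilde\xi$. That condition is equivalent to the one for $\xi$, because $|\xi|-|\xi'|\le|\tilde\xi|\le2\max(|\xi|,|\xi'|)$ and $\xi'\to0$ in probability. If it holds, Theorem~\ref{thm:main} gives the circular law. If it fails, then along some subsequence $D_n$ has a limit other than $\sqrt2$, and along that subsequence $\mu_{A_n}$ converges to a different law.

In Theorem~\ref{thm:sparse} we have $\EE\xi_n\to0$ and $n\operatorname{Var}\xi_n=1-p|\EE\xi|^2\to1$. The Lindeberg quantity is $\EE|\xi|^2\one_{|\xi|>\eps\sqrt{pn}}$, which tends to $0$. So (a) applies.

In (b), $D_n^2$ has a compound Poisson limit, and $\EE D_n^{2\alpha}\le2d\,\EE|\xi|^{2\alpha}$ for $\alpha\le1/2$. In (c), we have $\PP(|\xi-\xi'|>t)\sim2\PP(|\xi|>t)$. By the classical stable limit theorem, $D_n^2$ converges to a positive $(s/2)$-stable law depending only on $s$, and its moments of each order less than $s/2$ are bounded. Theorem~\ref{thm:main} applies in both cases.
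\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi, \emph{The longest path in a random graph}, Combinatorica \textbf{1} (1981), 1--12.

\bibitem{Bai} Z.~D.~Bai, \emph{Circular law}, Ann. Probab. \textbf{25} (1997), 494--529.

\bibitem{BH} Z.~D.~Bai and J.~Hu, \emph{A revisit of the circular law}, arXiv:2408.13490.

\bibitem{BR} A.~Basak and M.~Rudelson, \emph{The circular law for sparse non-Hermitian matrices}, Ann. Probab. \textbf{47} (2019), 2359--2416.

\bibitem{BGM} F.~Benaych-Georges, A.~Guionnet and C.~Male, \emph{Central limit theorems for linear statistics of heavy tailed random matrices}, Comm. Math. Phys. \textbf{329} (2014), 641--686.

\bibitem{BEHW} A.~Blumer, A.~Ehrenfeucht, D.~Haussler and M.~K.~Warmuth, \emph{Learnability and the Vapnik--Chervonenkis dimension}, J. ACM \textbf{36} (1989), 929--965.

\bibitem{BCC} C.~Bordenave, P.~Caputo and D.~Chafa\"{\i}, \emph{Spectrum of non-Hermitian heavy tailed random matrices}, Comm. Math. Phys. \textbf{307} (2011), 513--560.

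\bibitem{Gir} V.~L.~Girko, \emph{Circular law}, Theory Probab. Appl. \textbf{29} (1985), 694--706.

\bibitem{GT} F.~G\"otze and A.~Tikhomirov, \emph{The circular law for random matrices}, Ann. Probab. \textbf{38} (2010), 1444--1491.

\bibitem{Hal} G.~Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. \textbf{8} (1977), 197--211.

\bibitem{HS} Y.~Han and Z.~Song, \emph{A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices}, arXiv:2611.25547.

\bibitem{HW} D.~Haussler and E.~Welzl, \emph{$\eps$-nets and simplex range queries}, Discrete Comput. Geom. \textbf{2} (1987), 127--151.

\bibitem{HH} Y.~He and J.~Huang, \emph{The oriented Kesten--McKay law for random regular digraphs}, arXiv:2609.05297.

\bibitem{Jung} P.~Jung, \emph{L\'evy--Khintchine random matrices and the Poisson weighted infinite skeleton tree}, Trans. Amer. Math. Soc. \textbf{370} (2018), 641--668.

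\bibitem{KKS} J.~Kahn, J.~Koml\'os and E.~Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. \textbf{8} (1995), 223--240.

\bibitem{Kes} H.~Kesten, \emph{A sharper form of the Doeblin--L\'evy--Kolmogorov--Rogozin inequality for concentration functions}, Math. Scand. \textbf{25} (1969), 133--144.

\bibitem{RT} M.~Rudelson and K.~Tikhomirov, \emph{The sparse circular law under minimal assumptions}, Geom. Funct. Anal. \textbf{29} (2019), 561--637.

\bibitem{SSSa} A.~Sah, J.~Sahasrabudhe and M.~Sawhney, \emph{The sparse circular law, revisited}, arXiv:2310.17600.

\bibitem{SSSb} A.~Sah, J.~Sahasrabudhe and M.~Sawhney, \emph{The limiting spectral law for sparse iid matrices}, arXiv:2310.17635.

\bibitem{Sal} J.~Salez, \emph{Weighted enumeration of spanning subgraphs in locally tree-like graphs}, Random Structures Algorithms \textbf{43} (2013), 377--397.

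\bibitem{TV06} T.~Tao and V.~Vu, \emph{On random $\pm1$ matrices: singularity and determinant}, Random Structures Algorithms \textbf{28} (2006), 1--23.

\bibitem{TV08} T.~Tao and V.~Vu, \emph{Random matrices: the circular law}, Commun. Contemp. Math. \textbf{10} (2008), 261--307.

\bibitem{TV10} T.~Tao and V.~Vu, \emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M.~Krishnapur, Ann. Probab. \textbf{38} (2010), 2023--2065.

\bibitem{Wood} P.~M.~Wood, \emph{Universality and the circular law for sparse random matrices}, Ann. Appl. Probab. \textbf{22} (2012), 1266--1300.

\end{thebibliography}

\end{document}
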